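# Small data scattering for the three-dimensional Zakharov system without symmetry or weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and scattering for small solutions of the Zakharov system on $\mathbb R^3$ in translation-invariant spaces. The result covers the whole subcritical Sobolev range of the Bejenaru–Herr local theory, including the energy regularity $H^1\times L^2$. The only extra hypothesis is a logarithmic condition on the wave datum at frequency zero. The proof rests on a global-in-time trilinear wave–Schrödinger estimate in $V^2$.

## 1. Introduction

We study the Zakharov system in first order form,
$$i\partial_tu+\Delta u=(\operatorname{Re}N)u,\qquad i\partial_tN+|\nabla|N=-|\nabla||u|^2 .\tag{1.1}$$

**Known results.** In four dimensions, small data scattering is due to Bejenaru, Guo, Herr and Nakanishi [BGHN]. Candy [C2] reduced scattering below the ground state to excluding a minimal solution, and Candy and Nakanishi [CN] recently excluded it.

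In the physical dimension three, even the small data theory is incomplete. Small energy solutions are global [BC]. Bejenaru and Herr [BH] proved local well-posedness in $H^s\times H^l$ for
$$l>-\tfrac12,\qquad l\le s\le l+1,\qquad 2s>l+\tfrac12.\tag{1.2}$$
This range approaches the critical point $(0,-\frac12)$. Small data scattering has been proved in the following classes:

- radial data in the energy space, by Guo and Nakanishi [GN1] (see [GNW, GN2] for large radial data);
- energy data with one angular derivative, by Guo, Lee, Nakanishi and Wang [GLNW], and with more than $3/4$ of an angular derivative, by Guo [G];
- smooth, spatially localized data, by Hani, Pusateri and Shatah [HPS].

Each class singles out an origin. Candy and Nakanishi [CN, §1] write: "It remains an open problem to prove small data scattering in the whole energy space or any translation-invariant space when $d=3$."

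**New results.** For $\mu\in2^{\mathbb Z}$ let $\dot\Pi_\mu$ be the Fourier projection onto $\mu/2<|\xi|\le\mu$. Put $\Pi_\lambda=\dot\Pi_\lambda$ for $\lambda\ge2$, and let $\Pi_1$ project onto $|\xi|\le1$. Define
$$\|h\|_{\mathcal H^l}=\|h\|_{H^l}+\sum_{\mu\le1}\log^6(2/\mu)\,\|\dot\Pi_\mu h\|_2 .$$
This norm is invariant under translations and under the free wave flow. The space $\mathcal H^0$ contains $L^2\cap\dot H^{-\epsilon}$ for every $\epsilon>0$, and $L^2\cap L^p$ for every $1\le p<2$.

**Theorem 1.** *Let $d=3$ and assume (1.2).*

*(a) There is $\varepsilon>0$ with the following property. If $\|u_0\|_{H^s}+\|N_0\|_{\mathcal H^l}\le\varepsilon$, then (1.1) has a global solution $(u,N)\in C(\mathbb R;H^s\times\mathcal H^l)$ with these data, and*
$$\big(e^{-it\Delta}u(t),\,e^{-it|\nabla|}N(t)\big)\quad\text{converges in }H^s\times\mathcal H^l\text{ as }t\to\pm\infty .$$
*The solution is unique in a small ball of the space defined in §8. It depends on the data in a Lipschitz way, uniformly in time.*

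*(b) For every $N_0\in\mathcal H^l$, of any size, global existence and scattering hold when $\|u_0\|_{H^s}\le\varepsilon(N_0)$.*

This solves the translation-invariant problem quoted above. For $(s,l)=(1,0)$ the solution is the usual energy solution, by the uniqueness theorem of [MN]. **We do not remove the logarithm.** Scattering in the whole energy space remains open, and Theorem 1 does not contain the radial and angular results, which need no low-frequency condition.

The main estimate concerns the form $\Lambda(N,u,w)=\iint Nu\bar w\,dx\,dt$.

**Theorem 2.** *Let $\lambda\ge1$ and $\mu\le2\lambda$ be dyadic, and put $A=2+\lambda+\mu^{-1}$. Suppose that $N=\dot\Pi_\mu N$, that $u,w$ have frequencies in $|\xi|\le\lambda$, and that one of $u,w$ is in the range of $\Pi_\lambda$. Then, uniformly in the time interval,*
$$|\Lambda(N,u,w)|\lesssim\lambda^{-1/2}(\log A)^6\,\|N\|_{V^2}\|u\|_{V^2}\|w\|_{V^2}.$$

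**Method.** Strichartz estimates do not give enough time integrability to prove this. Instead we measure the overlap between the sound waves that $u\bar w$ emits at two different times. We rewrite the overlap as a two-body Schrödinger problem whose potential is concentrated near a Mach cone (§4). The resulting collision terms are summable with room to spare (§5). This gives the estimate with a polynomial loss in $A$ (§6). Finally, an estimate for free waves (§3) turns the polynomial loss into a logarithm (§7).

Several ideas are borrowed. The Cauchy–Schwarz argument in §3 is of the type used in [F]. The two-body viewpoint comes from interaction Morawetz estimates, as in [PV]. Flux bounds across transversal surfaces are used as in [T], and the Whitney and atomic decompositions as in [KeT]. For related recent work on trilinear transference and the quadratic NLS, see [BBC].

## 2. Tools

Time runs over a bounded interval, and no constant depends on it. Functions are extended by zero when needed. The *profile* of a Schrödinger component $u$ is $e^{-it\Delta}u(t)$, and that of a wave component $N$ is $e^{-it|\nabla|}N(t)$.

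A *step wave* equals a free wave on each of finitely many disjoint intervals, its steps, and vanishes elsewhere. An *$n$-step wave* has at most $n$ steps, each of $L^2$ norm at most $1$. The space $U^2$ is the atomic space generated by step waves whose squared step norms sum to $1$. The space $V^2$ consists of functions with right-continuous profile of bounded quadratic variation in $L^2$.

We use the following published results.

**(T1)** [KoT; HHK, §2.] We have $U^2\subset V^2$, and:

- If $\|v\|_{V^2}\le1$, then $v=C\sum_{n\in2^{\mathbb N}}n^{-1/2}v_n$ in $L^\infty_tL^2_x$, where $v_n$ is an $n$-step wave with the same frequency support.
- The $U^2$ norm of the Duhamel integral of $F$ is $\lesssim\sup\{|\iint F\bar v|:\|v\|_{V^2}\le1\}$.
- The part of $v$ with *modulation* $\gtrsim d$, meaning that its profile has time frequencies $\gtrsim d$, has $L^2_{t,x}$ norm $\lesssim d^{-1/2}\|v\|_{V^2}$.

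**(T2)** [KeT.] Free Schrödinger waves with $L^2$ data lie in $L^2_tL^6_x$, $L^{8/3}_tL^4_x$ and $L^4_tL^3_x$. Free half-waves with $\dot H^{1/2}$ data lie in $L^4_{t,x}$.

**(T3)** The Radon transform maps $L^{4/3}(\mathbb R^3)$ to $L^4(S^2\times\mathbb R)$ [OS]. Convolution with surface measure on the unit sphere maps $L^{4/3}(\mathbb R^3)$ to $L^4(\mathbb R^3)$ [Li].

**(T4)** [C1, Theorem 1.2.] Let $U,w$ be Hilbert space valued free Schrödinger waves on $\mathbb R^{1+3}$. Suppose their frequencies lie in balls of radius $d\ll1$ whose centres are at distance $1$. Then
$$\big\||U||w|\big\|_{L^{3/2}_tL^2_x}\lesssim d^{2/3}\|U(0)\|_2\|w(0)\|_2 .$$

## 3. An estimate for free waves

Put $\Omega(\xi_1,\xi_2)=|\xi_1|^2-|\xi_2|^2-|\xi_1-\xi_2|$, and write $\delta_0$ for the Dirac mass.

**Lemma 3.1.** *Let $h,f,g\ge0$. Suppose that $h$ is supported in $\mu/4\le|\eta|\le2\mu$, and that $f,g$ are supported in the frequency sets allowed for $u,w$ in Theorem 2. Then, uniformly in $\tau\in\mathbb R$,*
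$$\iint h(\xi_1-\xi_2)f(\xi_1)g(\xi_2)\,\delta_0(\Omega-\tau)\,d\xi_1d\xi_2\lesssim\lambda^{-1/2}\|h\|_2\|f\|_2\|g\|_2 .$$

*Proof.* If $G$ has Hessian $\ge\gamma>0$ on a convex planar set, then $\int\delta_0(G)\le2\pi/\gamma$ over that set. Indeed, the level curve has curvature at least $\gamma/|\nabla G|$ and total curvature at most $2\pi$.

Cut $f$ and $g$ into cubes of side $\mu/1000$. Each cube interacts with $O(1)$ others, so it suffices to treat one pair. All differences $\xi_1-\xi_2$ then have size $\sim\mu$ and nearly the same direction.

*Case $\lambda\lesssim1+\mu$.* Apply Cauchy–Schwarz in $\xi_2$, and then in the inner integral to separate $h$ from $f$. The square of the best constant is at most
$$\sup_{\eta,\xi_1}\int\delta_0\big(\Omega(\xi_2+\eta,\xi_2)-\tau\big)\,\delta_0\big(\Omega(\xi_1,\xi_2)-\tau\big)\,d\xi_2 .$$
The first factor is $(2|\eta|)^{-1}$ times Lebesgue measure on a plane orthogonal to $\eta$. On this plane, within the cube, $|\xi_2|^2+|\xi_1-\xi_2|$ has Hessian $\gtrsim1+\mu^{-1}$. So the supremum is $\lesssim(1+\mu)^{-1}\lesssim\lambda^{-1}$.

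*Case $\lambda\gg1+\mu$.* Apply Cauchy–Schwarz in $\eta$, and then separate $f$ from $g$. The square of the constant is at most the supremum over $\xi,\xi'$ of
$$\int\delta_0\big(\Omega(\xi,\xi-\eta)-\tau\big)\,\delta_0\big(\Omega(\xi'+\eta,\xi')-\tau\big)\,d\eta\ \le\ \frac12\int\delta_0\Big(P\cdot\omega-1-\frac{\tau}{\omega\cdot(\xi-\xi')}\Big)d\omega .$$
Here $\omega=\eta/|\eta|$ ranges over a small cap, and $P=\xi+\xi'$ has size $\sim\lambda$.

Choose the first axis along $\xi-\xi'$ and write $\omega=(1,\theta)/\langle\theta\rangle$ with $|\theta|\le\frac1{10}$. The integral is $\lesssim\int\delta_0(G)\,d\theta$, where
$$G=P_1+P'\cdot\theta-\langle\theta\rangle-\nu\langle\theta\rangle^2,\qquad\nu=\tau/|\xi-\xi'| .$$
Fix a small $c>0$. If $|\nu|\ge c\lambda$, the Hessian of $G$ is definite and of size $\gtrsim\lambda$. If $|\nu|<c\lambda$ and $G$ has a zero, then $|P'|\gtrsim\lambda$, and the derivative of $G$ in the direction of $P'$ is $\gtrsim\lambda$. In both cases $\int\delta_0(G)\lesssim\lambda^{-1}$. ∎

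## 4. Radiation emitted at different times

In §§4–7 we fix $\lambda,\mu,A$. We write $X\lessapprox Y$ for $X\le A^CY$ with an absolute constant $C$, while $\lesssim$ has absolute constants. The letter $\delta$ denotes small positive absolute constants that may change from line to line.

### 4.1. Localization

Choose $\lessapprox1$ real smooth symbols $m$, each supported in a ball of radius $A^{-C_0}$ and with derivatives $\lessapprox1$. We require $\sum m^2\le1$, with equality on $\mu/2\le|\eta|\le\mu$. The letter $m$ also denotes the Fourier multiplier.

Fix one $m$, and rotate so that its ball is centred at $re_1$, where $r\sim\mu$. Let $\mathcal C$ be the closed cap of unit vectors within $A^{-C_0/2}$ of $e_1$. For $C_0$ large, $|(\omega-e_1)\cdot\xi|\le r/1000$ whenever $\omega\in\mathcal C$ and $|\xi|\le4\lambda$. Define the slabs
$$S_\pm=\{|\xi|\le\lambda:\ |2\xi\cdot e_1-1\mp r|\le r/10\}.$$
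Let $u^+$ and $w^-$ be the projections of $u$ to $S_+$ and of $w$ to $S_-$. For $\circ\in\{\mathrm{res},\mathrm{nr}\}$ put
$$F^{\rm res}=m(u^+\overline{w^-}),\qquad F^{\rm nr}=m(u\bar w)-F^{\rm res},\qquad\Phi^\circ_I=\int_Ie^{it|\nabla|}F^\circ(t)\,dt .$$
If $N=e^{it|\nabla|}h_k$ on its steps $I_k$, and $\tilde m(\eta)=m(-\eta)$, then
$$\Lambda(N,u,w)=\sum_m\sum_k\int(\tilde mh_k)\big(\Phi^{\rm res}_{I_k}+\Phi^{\rm nr}_{I_k}\big)\,dx .\tag{4.1}$$

Since $\Omega=|\eta|\big(\frac\eta{|\eta|}\cdot(\xi_1+\xi_2)-1\big)$ with $\eta=\xi_1-\xi_2$, every interaction in $F^{\rm nr}$ has $|\Omega|\ge r^2/20$. Hence, for free $u,w$,
$$\Phi^{\rm nr}_{[t_1,t_2]}=E(t_2)-E(t_1),\qquad E(t_0)=\int k(t_0-t)e^{it|\nabla|}F^{\rm nr}(t)\,dt,\qquad|k(t)|\lessapprox\langle t\rangle^{-3}.\tag{4.2}$$

We also need the kernel
$$K(\tau,z)=(2\pi)^{-3}\int m(\eta)^2e^{i(\tau|\eta|-z\cdot\eta)}d\eta=\overline{K(-\tau,-z)} .$$
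For $\tau\ge1$ it has the form
$$K(\tau,z)=(\partial_\varphi\kappa)(\tau-|z|,\tau,z)+O\big(A^C\tau^{-10}\langle z\rangle^{-10}\big).\tag{4.3}$$
Here $\kappa(\varphi,\tau,z)$ is supported where $|z|\sim\tau$ and $z/|z|$ lies in the cap of half the radius of $\mathcal C$, and
$$|\kappa|+|\partial_\varphi\kappa|+\tau|\nabla_{\tau,z}\kappa|\lessapprox\tau^{-1}\langle\varphi\rangle^{-40}.$$
Indeed, away from this region the phase is nonstationary. Inside it, write $\eta=\rho\omega$. Stationary phase in $\omega$ gives $|z|^{-1}e^{-i\rho|z|}$ times a symbol of order zero in $z$. The $\rho$ integral is then a Schwartz function of $\tau-|z|$. It has a Schwartz primitive because $\rho\sim r$. In particular $|K|\lessapprox\langle\tau\rangle^{-1}$.

### 4.2. Flux across transversal surfaces

Let $v=e^{i\alpha t\Delta}v_0$, with $\alpha\in\{1,2\}$, have frequencies in a set $\Xi\subset\{|\xi|\le\lambda\}$. Call a real function $H(t,y)$ *transversal* to $v$ if it is $1$-Lipschitz in $y$ and
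$$|H(t+t',y+2\alpha t'\xi)-H(t,y)|\ge r|t'|/4\qquad\text{for all }t,t',y\text{ and all }\xi\in\Xi .$$

**Lemma 4.1.** *If $H$ is transversal to $v$, then $\iint\langle H\rangle^{-2}|v|^2\lessapprox\|v_0\|_2^2$. Moreover, for every interval $J$ and $1\le D\le|J|$,*
$$\int_{5J}\!\int\langle y/D\rangle^{-20}\langle H\rangle^{-2}|v|^2\lessapprox\frac1D\int_{9J}\!\int\langle y/D\rangle^{-10}|v|^2 .$$

*Proof.* By a partition of unity, insert a smooth cutoff $\chi$ to a ball of radius $r/100$ containing a point $\xi_0\in\Xi$. Fix $j\in\mathbb Z$. If $(t,y)$ is the difference of two points of $\{|H-j|\le1\}$, then $|y-2\alpha t\xi_0|\ge r|t|/4-2$. At such $(t,y)$ the kernel of $\chi^2e^{i\alpha t\Delta}$ is $\lessapprox\langle(t,y)\rangle^{-10}$. The $TT^*$ argument and Schur's test show that $\chi e^{i\alpha t\Delta}$ maps $L^2$ to $L^2(\{|H-j|\le1\})$ with norm $\lessapprox1$. Summing in $j$ gives the first claim.

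Next let $D'\ge D$ and consider the region $|t-t_0|\le D$, $|y|\le D'$. Apply the bound just proved to the part of $v(t_0)$ in $|y|\le A^CD'$. For the remaining part use the rapid decay of the kernel. The integral of $\langle H\rangle^{-2}|v|^2$ over the region is therefore $\lessapprox\int\langle y/D'\rangle^{-10}|v(t_0)|^2$. Sum over $D'=2^kD$ with weights $2^{-20k}$, and average over $t_0$. ∎

### 4.3. The two-body estimate

From here through Lemma 6.1, $u=e^{it\Delta}f$ and $w=e^{it\Delta}g$ are free waves with frequencies in $S_+$ and $S_-$, and similarly with subscripts. We write $\Phi_I(u,w)$ for $\Phi_I^{\rm res}$.

The letter $J$ runs over the intervals of length $R\ge R_0$ in a translate of the dyadic grid. Here $R_0$ is a dyadic number comparable to a large fixed power of $A$. Define
$$\Gamma_D(f,g;J)=\frac1D\int_{9J}\iint\Big\langle\frac{x-x'}D\Big\rangle^{-10}|u(t,x)|^2|w(t,x')|^2\,dx\,dx'dt .$$
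This measures the pairs that pass within distance $D$ of each other during $9J$.

**Lemma 4.2.** *There are functionals $\mathcal G_J(f,g)\ge0$, whose square roots are seminorms in each variable, with the following properties.*

*(a) If the intervals $I',I''\subset5J$ lie on opposite sides of $J$, then*
$$|\langle\Phi_{I'}(u_1,w_1),\Phi_{I''}(u_2,w_2)\rangle|\lessapprox\mathcal G_J(f_1,g_2)+\mathcal G_J(f_2,g_1)+\int_{I'}\!\int_{I''}\frac{\|u_1w_1(t)\|_2\|u_2w_2(t')\|_2}{|t-t'|^{10}}\,dt'dt .$$

*(b) For $L\ge1$ and $D=\min(R,\sqrt{LR})$,*
$$\mathcal G_J(f,g)\lessapprox L^{-1/5}\Gamma_R(f,g;J)+\Gamma_D(f,g;J).$$

*(c) We have $\sum_{|J|=R}\Gamma_R(f,g;J)\lessapprox\|f\|_2^2\|g\|_2^2$, and*
$$\sum_{|J|=R}\mathcal G_J(f,g)\lessapprox\iint\big(1+R\big||\xi+\xi'|-1\big|\big)^{-1/5}|\hat f(\xi)|^2|\hat g(\xi')|^2\,d\xi\,d\xi' .$$

*Proof.* **Step 1: an identity.** Assume that $I'$ is to the right of $I''$. The inner product in (a) equals
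$$\int_{I'}\!\int_{I''}\iint K(t-t',x-x')\;u_1(t,x)w_2(t',x')\;\overline{w_1(t,x)u_2(t',x')} .$$
The error in (4.3) produces the last term in (a).

Let $\Psi_{f,g}(T,P,y)$ be the unitary Fourier transform in $X$ of $u(T,X+\frac y2)w(T,X-\frac y2)$. With $P=\xi+\xi'$ and $q=(\xi-\xi')/2$ we have
$$(T+\tfrac\tau2)|\xi|^2+(T-\tfrac\tau2)|\xi'|^2=T\big(\tfrac12|P|^2+2|q|^2\big)+\tau P\cdot q .$$
So the Fourier transform in $X$ of $u(T+\frac\tau2,X+\frac z2)\,w(T-\frac\tau2,X-\frac z2)$ is $\Psi_{f,g}(T,P,z-\tau P)$. By Plancherel in $X$, the main term equals
$$\iiint V(T,P,y)\,\Psi_{f_1,g_2}(T,P,y)\,\overline{\Psi_{f_2,g_1}(T,P,-y)}\,dy\,dP\,dT,$$
where
$$V=\int_{\tau_1(T)}^{\tau_2(T)}(\partial_\varphi\kappa)(\varphi,\tau,z)\,d\tau,\qquad z=y+\tau P,\qquad\varphi=\tau-|z| .$$
The limits $\tau_i(T)$ are $2$-Lipschitz, and $V=0$ if $\tau_1>\tau_2$. Only $T\in5J$, $\tau\sim R$ and $|y|\lessapprox R$ contribute. Define
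$$\mathcal G_J(f,g)=\sup_{I',I''}\sum_\pm\iiint|V(T,P,y)|\,|\Psi_{f,g}(T,P,\pm y)|^2 .$$
Then (a) holds.

**Step 2: transversality.** Fix $P\in S_++S_-$, so that $|P\cdot e_1-1|\le r/10$. Up to a phase, $\Psi(\cdot,P,\cdot)$ is a free wave for $e^{2iT\Delta}$, and its velocities satisfy $4q\cdot e_1\ge1.8r$. Consequently
$$H(T,y)=\max_{\omega'\in\mathcal C'}\big(\omega'\cdot y+\tau(T)(\omega'\cdot P-1)\big)\tag{4.4}$$
is transversal to $\Psi(T,P,\pm y)$, for every compact $\mathcal C'\subset\mathcal C$ and every $2$-Lipschitz function $\tau(T)$. On the support of $\kappa$, the function $-\varphi$ at $\tau=\tau(T)$ equals (4.4) with $\mathcal C'=\mathcal C$. Put
$$\gamma_D(P)=\frac1D\int_{9J}\int\langle y/D\rangle^{-10}|\Psi(T,P,y)|^2\,dy\,dT .$$
Then $\int\gamma_D\,dP=\Gamma_D$. Lemma 4.1 with $H=y_1-j$, $j\in\mathbb Z$, gives
$$\sum_{|J|=R}\gamma_D(P)\lessapprox\|\Psi(0,P,\cdot)\|_2^2 .\tag{4.5}$$

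**Step 3: splitting the potential.** Let $\sigma=|P|-1$, $\omega=z/|z|$ and $b=\omega\cdot P-1$. Let $P_\perp$ be the part of $P$ orthogonal to $\omega$. Then
$$\frac{d\varphi}{d\tau}=-b,\qquad\frac{db}{d\tau}=\frac{|P_\perp|^2}{|z|},\qquad|P_\perp|^2=(\sigma-b)(2+\sigma+b),\qquad y=\tau(\omega-P)-\varphi\omega .\tag{4.6}$$
Take $L\ge\max(1,R|\sigma|)$ and $b_0=L^{3/5}/R$. With a smooth cutoff in the integrand, write $V=V_0+V_1$, where $|b|\le b_0$ in $V_0$ and $|b|\ge b_0/2$ in $V_1$.

In $V_1$ use $\partial_\varphi\kappa=-b^{-1}\big(\frac{d\kappa}{d\tau}-\partial_\tau\kappa-P\cdot\nabla_z\kappa\big)$ and integrate by parts. This gives
$$|V_1|\lessapprox\frac1{Rb_0}\sum_{i=1,2}\langle\varphi(\tau_i)\rangle^{-40}+\Big(\frac1{Rb_0}+\frac{|\sigma|}{Rb_0^2}\Big)\frac1R\int\langle\varphi(\tau)\rangle^{-40}d\tau ,$$
with each term restricted to the support of $\kappa$. The coefficients are $O(L^{-1/5})$. By Step 2 and Lemma 4.1, $V_1$ contributes $\lessapprox L^{-1/5}\gamma_R(P)$.

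In $V_0$, if $L\le R$, then $|\omega-P|^2=b^2+|P_\perp|^2\lessapprox L/R$. So for every $L$ we have $|y|\lessapprox|\varphi|+D$ with $D=\min(R,\sqrt{LR})$. Hence $\langle\varphi\rangle^{-40}\lessapprox\langle\varphi\rangle^{-2}\langle y/D\rangle^{-20}$. By Lemma 4.1 for each fixed $\tau$, $V_0$ contributes $\lessapprox\gamma_D(P)$.

**Step 4: the Mach cone.** Suppose that $R|\sigma|$ exceeds a large absolute constant $L_0$, and take $L=R|\sigma|$. Then $b_0\le|\sigma|/2$. Since $b\le\sigma$, we have $V_0=0$ if $\sigma<0$.

Let $\sigma>0$. The function $b$ is monotone in $\tau$, and $db/d\tau\gtrsim\sigma/R$ on the support of the integrand. So this support has measure $\lesssim Rb_0/\sigma=RL^{-2/5}$.

The circle $\{\omega'\in S^2:\omega'\cdot P=1\}$ has angular radius at least $\sqrt\sigma/|P|$. Thus $|b|\le b_0$ places $\omega$ within $O(b_0/\sqrt\sigma)$ of this circle. This distance is $\lessapprox R^{-2/5}$, so for $R\ge R_0$ the nearest point of the circle lies in $\mathcal C$. Let
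$$H(y)=\max\{\omega'\cdot y:\ \omega'\in\mathcal C,\ \omega'\cdot P=1\}.$$
This function has the form (4.4). For these $\omega'$, (4.6) gives $\omega'\cdot y=-\frac\tau2|\omega-\omega'|^2-\varphi\,\omega\cdot\omega'$. Therefore $|H(y)|\lesssim|\varphi|+Rb_0^2/\sigma=|\varphi|+L^{1/5}$, and
$$|V_0|\lessapprox L^{-2/5}\langle H/L^{1/5}\rangle^{-2}.$$
Apply Lemma 4.1 to the functions $H-j$, $j\in\mathbb Z$. We find that $V_0$ contributes $\lessapprox L^{-1/5}\gamma_R(P)$.

**Conclusion.** Given $L\ge L_0$, use Step 3 when $R|\sigma|\le L$. Otherwise use Steps 3 and 4 with $R|\sigma|$ in place of $L$. The contributions are, respectively,
$$L^{-1/5}\gamma_R(P)+\gamma_D(P)\qquad\text{and}\qquad(R|\sigma|)^{-1/5}\gamma_R(P).$$
Integration in $P$ gives (b); the case $L<L_0$ follows from $L=L_0$. Taking $L=L_0$ and using (4.5) gives (c). ∎

## 5. Summing over collisions

For dyadic $a\ge1$, call $f$ an *$a$-atom* if $\|f\|_2\le1$, $\|\hat f\|_\infty\le a$ and $|\{\hat f\ne0\}|\le5\lambda^3a^{-2}$.

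Every $f$ with frequencies in $|\xi|\le\lambda$ is a sum $\sum_ac_af_a$ of atoms with disjoint frequency supports, where $\sum c_a^2\lesssim\|f\|_2^2$. To see this, let $f^*$ be the decreasing rearrangement of $|\hat f|$. Cut $\hat f$ according to the intervals $(a^{-2}/4,a^{-2}]$ for $a\ge2$ and $(1/4,\infty)$ for $a=1$. Let $c_a$ be the $L^2$ norm of the piece plus $a^{-1}f^*(a^{-2}/4)$.

If $\hat f,\hat g$ are supported in $|\xi|\le\lambda$ at distance $\gtrsim r$ from each other, then
$$\|uw\|_{L^2_{t,x}}\lessapprox\|\hat f\|_{4/3}\|g\|_2 .\tag{5.1}$$
Indeed, expand the square and use $2|\hat g(\xi_2)\hat g(\xi_4)|\le|\hat g(\xi_2)|^2+|\hat g(\xi_4)|^2$. This gives
$$\|uw\|_2^2\lesssim\|g\|_2^2\sup_{\xi_2}\iint|\hat f(\xi_1)||\hat f(\xi_3)|\,\delta_0\big((\xi_1-\xi_3)\cdot(\xi_3-\xi_2)\big)\,d\xi_1d\xi_3 .$$
In polar coordinates for $\xi_3-\xi_2$, the $\xi_1$ integral is $|\xi_3-\xi_2|^{-1}$ times a Radon transform. Now apply (T3).

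**Lemma 5.1.** *Let $f$ be an $a$-atom, $g$ an $a'$-atom, and $M=\max(a/R,R/a,a'/R,R/a')$. Then*
$$\sum_{|J|=R}\mathcal G_J(f,g)\lessapprox M^{-1/24}.$$

*Proof.* By (5.1), $\sum_J\Gamma_D\lessapprox D^2/\max(a,a')$. So Lemma 4.2(b),(c) bounds the sum by $L^{-1/5}+LR/\max(a,a')$.

By (T3), the integral of $|\hat f(\xi)|^2|\hat g(\xi')|^2$ over $||\xi+\xi'|-1|\le\epsilon$ is $\lessapprox\epsilon\sqrt{aa'}$; for $\epsilon\ge1/2$ this is trivial. So Lemma 4.2(c) also bounds the sum by $L^{-1/5}+L\sqrt{aa'}/R$.

Optimizing in $L$, the sum is
$$\lessapprox\min\big(R/\max(a,a'),\ \sqrt{aa'}/R\big)^{1/6}.$$
If $\max(a,a')\ge RM^{1/2}$, use the first entry. Otherwise $\min(a,a')=R/M$, and the second entry is at most $M^{-1/4}$. ∎

**Proposition 5.2.** *There is an absolute $p\in(2/3,1)$ such that, for $\|f\|_2,\|g\|_2\le1$,*
$$\sum_J\mathcal G_J(f,g)^p\lessapprox1,\qquad\sum_J\beta_J(g)^9\lessapprox1,\quad\text{where }\beta_J(g)=\sup_{\|f\|_2\le1}\mathcal G_J(f,g).$$
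*The sums include all lengths $R\ge R_0$. The second estimate also holds with $f$ and $g$ exchanged.*

*Proof.* **Step 1: frequency cubes.** Fix $R$, $L$ and $D=\min(R,\sqrt{LR})$. Cut $f$ and $g$ into frequency cubes $c,c'$ of side $1/D$. The weight $\langle y/D\rangle^{-10}$ is comparable to a weight with Fourier support in $|\eta|\le1/D$. Hence
$$\Gamma_D(f,g;J)\lesssim\sum_{c,c'}\Gamma_D(f_c,g_{c'};J).$$

For one pair of cubes, write $y=(y_\parallel,y_\perp)$ relative to the direction from $c'$ to $c$. We claim that for every $t\in J$,
$$\Gamma_D(f_c,g_{c'};J)\lessapprox\tilde\Gamma(t):=\iint\Big\langle\frac{y_\perp}D\Big\rangle^{-4}\Big\langle\frac{y_\parallel}R\Big\rangle^{-4}|u_c(t,x+y)|^2|w_{c'}(t,x)|^2\,dx\,dy .\tag{5.2}$$
Work with $\Psi(\cdot,P,\cdot)$ and factor its propagator into perpendicular and parallel parts. Note that $\langle y/D\rangle^{-10}\le\langle y_\perp/D\rangle^{-4}\langle y_\parallel/D\rangle^{-6}$.

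The perpendicular frequencies are $O(1/D)$ and the elapsed time is $O(D^2)$. So the perpendicular propagator has a Schwartz kernel at scale $D$, and it is bounded on $L^2(\langle y_\perp/D\rangle^{-4})$.

The parallel speeds lie between $r$ and $A^C$. A one-dimensional wave $\psi$ with such speeds satisfies
$$\frac1D\int_{9J}\int\langle y/D\rangle^{-6}|\psi|^2\lessapprox\int\langle y/R\rangle^{-4}|\psi(t)|^2 .$$
For data in $|y|\le A^CR$ this is the one-dimensional local smoothing estimate. Data at a larger distance $2^kR$ stay at that distance during $9J$, up to rapidly decaying tails, and so gain a factor $2^{-6k}$. This proves (5.2).

**Step 2: the second estimate.** For a line $Z$ put $\varpi_Z=\langle\operatorname{dist}(\cdot,Z)/D\rangle^{-2}$. Then
$$\tilde\Gamma(t)\le\|f_c\|_2^2\sup_Z\|\varpi_Zw_{c'}(t)\|_2^2 .$$
Any two lines have a common orthogonal direction. The one-dimensional dispersive estimate in that direction gives
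$$\|\varpi_Ze^{it\Delta}\varpi_{Z'}\|_{2\to2}\lesssim\min(1,D|t|^{-1/2}).$$
Take $n$ distinct intervals $J$ of length $R$, with centres $t_J$, and arbitrary lines $Z_J$. By $TT^*$ and Schur's test,
$$\sum_J\|\varpi_{Z_J}w_{c'}(t_J)\|_2^2\lesssim(Ln)^{1/2}\|g_{c'}\|_2^2 .$$
By Lemma 4.2(b),(c), the sum of $\beta_J(g)$ over these intervals is $\lessapprox nL^{-1/5}+(Ln)^{1/2}$. Choose $L=n^{5/7}$. Then the $n$th largest value of $\beta_J$ is $\lessapprox n^{-1/7}$, so $\sum_{|J|=R}\beta_J^8\lessapprox1$.

If $g$ is an $a'$-atom, decomposing $f$ into atoms and using Lemma 5.1 gives $\beta_J(g)\lessapprox\max(a'/R,R/a')^{-\delta}$. So for $g=\sum d_{a'}g_{a'}$, the triangle inequality gives
$$\Big(\sum_{|J|=R}\beta_J(g)^9\Big)^{1/18}\lessapprox\sum_{a'}d_{a'}\max(a'/R,R/a')^{-\delta}.$$
The right side is square summable in $R$. This proves the second estimate, and the argument is symmetric in $f$ and $g$.

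**Step 3: the first estimate.** Let $f,g$ be atoms as in Lemma 5.1, and let $0<\epsilon\le1$. Call $c$ *heavy* if $E_c=c\cap\{\hat f\ne0\}$ has measure at least $\epsilon a^{-2}$. Define heavy cubes for $g$ in the same way. Each function has $\lessapprox1/\epsilon$ heavy cubes.

By (5.1), the other cubes of $f$ contribute to $\sum_{|J|=R}\Gamma_D$ at most
$$A^CD^2\sum_ca^2|E_c|^{3/2}\lessapprox D^2\epsilon^{1/2}/a\le LM\epsilon^{1/2}.$$
The same holds for $g$.

For a pair of heavy cubes, $\tilde\Gamma(t)=\||U(t)||w_{c'}(t)|\|_2^2$. Here $U$ is the $L^2_y$-valued free wave formed from the weighted translates of $u_c$, and $\|U(0)\|_2^2\lesssim D^2R$. By (5.2) and a rescaling of (T4),
$$\sum_{|J|=R}\Gamma_D(f_c,g_{c'};J)^{3/4}\lessapprox\frac1R\int\tilde\Gamma^{3/4}dt\lessapprox\frac1R\cdot\frac{(D^2R)^{3/4}}{D}\le L^{1/4}.$$
Combining these bounds with Lemma 4.2, we obtain for $0<\gamma\le1$
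$$\sum_{|J|=R}\min(\mathcal G_J,\gamma)\lessapprox L^{-1/5}+LM\epsilon^{1/2}+\epsilon^{-2}L^{1/4}\gamma^{1/4}.$$
With $L=\gamma^{-1/40}$ and $\epsilon=L^{-4}$, this is $\lessapprox M\gamma^{1/200}$. A weighted geometric mean with Lemma 5.1 gives the bound $(\gamma/M)^\delta$. Multiplying by $\gamma^{p-1}$ and summing over dyadic $\gamma$, we get $\sum_{|J|=R}\mathcal G_J^p\lessapprox M^{-\delta}$ for some $p<1$ close to $1$.

For general $f=\sum c_af_a$ and $g=\sum d_{a'}g_{a'}$, the triangle inequality gives
$$\Big(\sum_{|J|=R}\mathcal G_J^p\Big)^{1/(2p)}\lessapprox\sum_{a,a'}c_ad_{a'}M^{-\delta}.$$
The right side is bounded by a product of two sequences that are square summable in $R$. The first estimate follows. ∎

## 6. A power gain for step waves

Decompose $I\times I$ into a neighbourhood of the diagonal of width $O(R_0)$ and Whitney squares $J'\times J''$. Here $J',J''$ are nonadjacent dyadic intervals of equal length with adjacent parents. If both meet $I$, there is a dyadic interval $J\subset I$ of the same length between them, with $J',J''\subset5J$. Each $J$ is used boundedly often. Lemma 4.2(a) and Young's inequality give
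$$\|\Phi_I(u,w)\|_2^2\lessapprox\|uw\|_{L^q(I;L^2)}^2+\sum_{J\subset I}\mathcal G_J(f,g),\qquad1\le q\le2 .\tag{6.1}$$
In particular $\|\Phi_I(u,w)\|_2\lessapprox\|f\|_2\|g\|_2$.

**Lemma 6.1.** *Let $I_1,\dots,I_n$ be disjoint intervals and $\Phi_j=\Phi_{I_j}(u_j,w_j)$, with all data of norm at most $1$.*

1. *If neither $u_j$ nor $w_j$ depends on $j$, then $\sum\|\Phi_j\|_2\lessapprox n^{1/2-\delta}$.*
2. *If one of them does not depend on $j$, then $\sum\|\Phi_j\|_2\lessapprox n^{1-\delta}$.*
3. *If one of them does not depend on $j$, then $\|\sum\Phi_j\|_2\lessapprox n^{1/2-\delta}$.*
4. *In general, $\|\sum\Phi_j\|_2^2\lessapprox n\log(2n)$.*

*Proof.* Use (6.1) with $q=4/3$. In case 1, (T2) and Proposition 5.2 show that $(\|\Phi_j\|_2)_j$ has $\ell^{2p}$ norm $\lessapprox1$. Since $2p<2$, Hölder's inequality proves 1.

For 2, say $w_j=w$. Then
$$\|\Phi_j\|_2^2\lessapprox\|w\|_{L^{8/3}(I_j;L^4)}^2+\sup_{J\subset I_j}\beta_J(g)^{1-p}.$$
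Both terms have norm $\lessapprox1$ in $\ell^{9/(1-p)}_j$. Hölder's inequality proves 2.

For 3 and 4, number the intervals in order of decreasing length. Let $M\ge1$, and call $j<k$ *far* from $k$ if $\operatorname{dist}(I_j,I_k)\ge M|I_k|$. Only $O(M)$ indices $j<k$ are not far.

Fix $t'\in I_k$ and $x'$. By (4.3), for $\pm(t-t')>0$,
$$|K(t-t',x-x')|\lessapprox\frac{\langle H_\pm\rangle^{-2}}{|t-t'|}+\langle t-t'\rangle^{-10},\qquad H_\pm=\max_{\omega\in\mathcal C}\pm\big(\omega\cdot(x-x')-(t-t')\big).$$
The functions $H_\pm$ are transversal to all $u_j$ and $w_j$, because $2\xi\cdot\omega-1$ is close to $r$ on $S_+$ and to $-r$ on $S_-$.

Let $\nu_d$ be the number of far intervals that meet $\{|t-t'|\sim d\}$, for dyadic $d$. Then $\nu_d\lesssim\min(n,d/|I_k|)$, and $\nu_d=0$ unless $d\gtrsim M|I_k|$. Lemma 4.1 gives
$$\sum_{j\text{ far}}\int_{I_j\cap\{|t-t'|\sim d\}}\int|K||u_j||w_j|\,dx\,dt\lessapprox\frac{\nu_d}d .$$
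If one factor does not depend on $j$, its squared weighted norms over the disjoint intervals $I_j$ sum to $\lessapprox1$. Cauchy–Schwarz then improves the bound to $\nu_d^{1/2}/d$.

Integrate against $|u_kw_k|(t',x')$, whose integral over $I_k\times\mathbb R^3$ is at most $|I_k|$, and sum in $d$. We find that $|\langle\sum_{j\text{ far}}\Phi_j,\Phi_k\rangle|$ is $\lessapprox\log(2n)$ in general and $\lessapprox M^{-1/2}$ in case 3.

Taking $M=1$ proves 4. In case 3, part 2 gives
$$\Big\|\sum\Phi_j\Big\|_2^2\lessapprox nM^{-1/2}+M\sum_k\|\Phi_k\|_2\lessapprox nM^{-1/2}+Mn^{1-\delta}.$$
Take $M=n^{\delta/2}$. ∎

We now drop the restriction to the slabs. In the next two propositions, $N,u,w$ are $n_0$-, $n_1$- and $n_2$-step waves with frequencies as in Theorem 2, and $n=\max n_i$.

**Proposition 6.2.** $|\Lambda(N,u,w)|\lessapprox n^{-\delta}(n_0n_1n_2)^{1/2}$.

*Proof.* It suffices to treat one $m$ in (4.1).

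*The resonant part.* By Lemma 6.1, on an interval where two of the functions are free and the third has $k$ steps, the contribution is $\lessapprox k^{1/2-\delta}$. If one is free and the other two have at most $k$ steps, it is $\lessapprox k^{1-\delta}$.

Order the step numbers as $n\ge n'\ge n''$. Cut time at the jumps of the two functions with fewer steps, or only at the jumps of the one with fewest. Hölder's inequality gives the two bounds
$$(nn')^{1/2}(n'/n)^\delta\qquad\text{and}\qquad(n'')^\delta n^{1-\delta}.$$
Use the first if $n/n'\ge n^\delta$, and the second otherwise.

*The nonresonant part.* This is a sum of two trilinear forms, with inputs $(u-u^+,w)$ and $(u^+,w-w^-)$. In each, some factor must have modulation $\gtrsim r^2$.

For a $k$-step wave, that part has $L^q_tL^2_x$ norm $\lessapprox k^{1/q}$. The wave and its high and low modulation parts all obey the $L^q_t$ estimates of (T2), with a factor $k^{1/q}$. If $N$ has high modulation, use Hölder's inequality in
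$$L^4_tL^2_x\times L^{8/3}_tL^4_x\times L^{8/3}_tL^4_x .$$
Otherwise use $L^4_{t,x}\times L^{8/3}_tL^2_x\times L^{8/3}_tL^4_x$. The result is $\lessapprox(n_0n_1n_2)^{3/8}$. ∎

## 7. The dependence on the frequencies

**Proposition 7.1.** $|\Lambda(N,u,w)|\lesssim\lambda^{-1/2}\log^3(An)\,(n_0n_1n_2)^{1/2}$.

*Proof.* Let $B$ be a power of two comparable to $(An)^{C_1}$. Call a quantity *negligible* if it is $O((An)^CB^{-\delta})$ with $C,\delta$ independent of $C_1$. For $C_1$ large, all the negligible quantities below add up to $O(A^{-1})$, which is acceptable.

**Step 1: one range of amplitudes.** Decompose each step of $u$ and $w$ into atoms. For the free waves of an $a$-atom and an $a'$-atom, (5.1) gives
$$\|u^+w^-\|_{L^2_{t,x}}^2+\|F^{\rm nr}\|_{L^2_{t,x}}^2\lessapprox1/\max(a,a').\tag{7.1}$$
For the second term, first cut into cubes of side $r/100$, so that the interacting cubes are separated.

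By (4.2), by (6.1) with $q=2$, and by Lemma 5.1, it follows that
$$\|\Phi_I^\circ\|_2\lessapprox\min(a/a',a'/a)^\delta$$
for every interval $I$ and both values of $\circ$.

Let $u^{(i)}$ collect the atoms of $u$ with $B^i\le a<B^{i+1}$, and define $w^{(i')}$ in the same way. By Schur's test, the pairs with $|i-i'|\ge2$ make a negligible contribution.

Fix $|i-i'|\le1$. Let $c_j$ be the $\ell^2$ norm of the atomic coefficients in the $j$th step of $u^{(i)}$, and define $d_j$ in the same way for $w^{(i')}$. The sum of $\sum_jc_j^2$ over $i$ is $O(n_1)$, and the sum of $\sum_jd_j^2$ over $i'$ is $O(n_2)$.

By (4.1) and Cauchy–Schwarz, it therefore suffices to replace $(u,w)$ by $(u^{(i)},w^{(i')})$, to normalize $\sum c_j^2=\sum d_j^2=1$, and to prove
$$\sum_m\sum_k\|\Phi^\circ_{I_k}\|_2^2\lesssim\lambda^{-1}\log^6B .\tag{7.2}$$
All atoms now have parameters between $B^{i-1}$ and $B^{i+2}$.

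**Step 2: long blocks are orthogonal.** Put $R_1=B^{i+3}$. Let $Q$ run over the intervals of length $R_1$, called *blocks*, in a translate of the dyadic grid. We claim that, after averaging over translations in $[0,R_1]$,
$$\|\Phi^\circ_I\|_2^2\lesssim\sum_Q\|\Phi^\circ_{I\cap Q}\|_2^2+\text{negligible}.\tag{7.3}$$

For the resonant part, expand the square. Equal and adjacent blocks give the first term. The other pairs of blocks make up Whitney squares of side $R\ge R_1$. On these, split into free pieces and into atoms, and apply Lemma 4.2(a), Lemma 5.1 and (7.1). The total is
$$\lessapprox(n\log B)^C\sum_{R\ge R_1}\big((R/B^{i+2})^{-1/24}+R^{-9}\big),$$
which is negligible.

For the nonresonant part, (4.2) gives $\Phi_I^{\rm nr}=\sum_QE_Q$. Here $E_Q$ collects the boundary terms at those jumps of $u,w$ and endpoints of $I$ that lie in $Q$. Since $|K|\lessapprox\langle\tau\rangle^{-1}$, two boundary terms in nonadjacent blocks have inner product $\lessapprox1/R_1$. Hence
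$$\|\Phi^{\rm nr}_I\|_2^2\le3\sum_Q\|E_Q\|_2^2+\text{negligible}.$$
The difference $\Phi^{\rm nr}_{I\cap Q}-E_Q$ consists of boundary terms at grid points. By (4.2) and (7.1), the average of $\sum_Q\|\Phi^{\rm nr}_{I\cap Q}-E_Q\|_2^2$ is $\lessapprox(n\log B)^C/R_1$. This proves (7.3).

**Step 3: transference.** Partition the blocks into $O(n)$ groups $\mathfrak g$. A block containing a jump of $u$ or $w$ is a group by itself. Each maximal run of the remaining blocks is also a group.

Let $c(\mathfrak g)^2$ be the sum of $c_j^2$ over the steps of $u$ that meet $\mathfrak g$, and define $d(\mathfrak g)$ in the same way. A step of $u$ and a step of $w$ meet only $O(1)$ common groups. So $\sum_{\mathfrak g}c(\mathfrak g)^2d(\mathfrak g)^2\lesssim1$, and (7.2) will follow from
$$\Big(\sum_{m,k}\sum_{Q\in\mathfrak g}\|\Phi^\circ_{I_k\cap Q}\|_2^2\Big)^{1/2}\lesssim\lambda^{-1/2}(\log B)^3c(\mathfrak g)d(\mathfrak g)+\text{negligible}.\tag{7.4}$$

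By duality, the left side equals $\sum_m\iint N_mF_m^\circ$, where $F^\circ_m$ is the function $F^\circ$ attached to $m$. Here $(N_m)_m$ is an $\ell^2$-valued step wave whose steps have length at most $R_1$ and whose squared step norms sum to $1$. If $\mathfrak g$ is a run, regard $u,w$ as free waves on $\mathbb R$. Otherwise restrict them to the block.

Let $v$ be the profile of a step wave whose steps have length at most $R_1$ and whose squared step norms sum to $c^2$. Then
$$\|v\|_{L^2_{t,x}}^2\le R_1c^2,\qquad\|v(\cdot+h)-v\|_{L^2_{t,x}}^2\lesssim|h|c^2 .$$
So its time Fourier transform has $L^1_\tau L^2_x$ norm $O(c)$ on $|\tau|\le1/R_1$ and on each dyadic shell. Put $R_2=B^{i-3}$. After a smooth truncation to $|\tau|\lesssim1/R_2$, the whole $L^1_\tau L^2_x$ norm is $O(c\log B)$.

Truncate $(N_m)$ in this way. The discarded part has $L^2_{t,x}$ norm $O(R_2^{1/2})$, so by (7.1) the error is negligible.

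In the case of a single block with jumps, truncate $u$ and $w$ as well. A discarded part has $L^1_tL^2_x$ norm $O(nR_2)$. The other Schrödinger factor has spatial Fourier transform of $L^\infty_tL^1_\xi$ norm $\lessapprox B^{1-i}$. Placing the wave in $L^\infty_tL^2_x$, we see that these errors are negligible too.

Now write the truncated profiles as superpositions of time exponentials. The bilinear symbol of $F_m^\circ$ is $m(\xi_1-\xi_2)$ times an indicator function, and $\sum m^2\le1$. So after taking absolute values and applying Cauchy–Schwarz in $m$, Lemma 3.1 applies to each triple of time frequencies. Integrating in these frequencies gives (7.4). ∎

**Proof of Theorem 2.** Normalize the three functions and expand them by (T1). Fix a large $C_2$. There are $O(\log^3A)$ terms with $\max n_i\le A^{C_2}$, and by Proposition 7.1 each is $O(\lambda^{-1/2}\log^3A)$. By Proposition 6.2 the remaining terms sum to $O(A^{-1})$. ∎

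## 8. Proof of Theorem 1

We need one nonresonant estimate in which no logarithm of the high frequency is lost.

**Lemma 8.1.** *Let $\lambda\ge2^{10}\lambda'$, $u=\Pi_\lambda u$, $w=\Pi_{\lambda'}w$, and let $N$ have frequency $\sim\lambda$. Then*
$$|\Lambda(N,u,w)|+|\Lambda(N,w,u)|\lesssim\lambda^{-1}(\lambda')^{1/2}\log^2(2\lambda')\,\|N\|_{V^2}\|u\|_{V^2}\|w\|_{U^2}.$$

*Proof.* Here $|\Omega|\sim\lambda^2$, so one factor has modulation $\gtrsim\lambda^2$. By (T1) it gains $\lambda^{-1}$ in $L^2_{t,x}$.

If this factor is $N$ or $u$, put the other of the two in $L^\infty_tL^2_x$. Then use $\|w\|_{L^2_tL^\infty_x}\lesssim(\lambda')^{1/2}\|w\|_{U^2}$, which follows from (T2) and Bernstein's inequality.

If it is $w$, we need the $L^2_{t,x}$ norms of $\Pi_{\lambda'}(Nu)$ and $\Pi_{\lambda'}(N\bar u)$. For $n_0$- and $n_1$-step waves these are
$$\lesssim\min\big(\lambda'\lambda^{-1/2}(n_0n_1)^{1/2},\ \lambda^{3/4}(n_0n_1)^{1/4}\big).$$
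The first bound is the elementary bilinear $L^2$ estimate on frequency cubes of side $\lambda'$, with relative velocity $\sim\lambda$. The second places both factors in $L^4_{t,x}$. By (T1), the constant for $V^2$ functions is $\lambda'\lambda^{-1/2}\log^2\lambda\lesssim(\lambda')^{1/2}\log^2(2\lambda')$. ∎

On a time interval, define spaces of continuous functions by
$$\|u\|_X^2=\sum_{\lambda\ge1}\lambda^{2s}\|\Pi_\lambda u\|_{U^2}^2,$$
$$\|N\|_Y=\Big(\sum_{\mu\ge2}\mu^{2l}\|\dot\Pi_\mu N\|_{U^2}^2\Big)^{1/2}+\sum_{\mu\le1}\log^6(2/\mu)\|\dot\Pi_\mu N\|_{U^2}.$$
Let $\mathcal I$ and $\mathcal J$ be the Schrödinger and half-wave Duhamel operators. We claim that
$$\|\mathcal I[(\operatorname{Re}N)u]\|_X\lesssim\|N\|_Y\|u\|_X,\qquad\|\mathcal J[|\nabla|(u\bar w)]\|_Y\lesssim\|u\|_X\|w\|_X .\tag{8.1}$$
By duality and complex conjugation, each dyadic term is a value of $\Lambda$. Note that (1.2) implies $s>0$.

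*The Schrödinger equation.* Let $\lambda_1$ be the input frequency and $\lambda_2$ the output frequency.

- If $\lambda_1\sim\lambda_2\sim\lambda$, use Theorem 2. Since $l>-\frac12$,
$$\sum_{\mu\lesssim\lambda}\lambda^{-1/2}\log^6(2+\lambda+\mu^{-1})\|\dot\Pi_\mu N\|_{U^2}\lesssim\|N\|_Y .$$
This is the only place where the low-frequency condition is needed.
- If $\lambda_2\ll\lambda_1\sim\mu$, Theorem 2 gives the summable coefficient $\lambda_2^s\lambda_1^{-1/2-l-s}\log^6\lambda_1$.
- If $\lambda_1\ll\lambda_2\sim\mu$, Lemma 8.1 gives the coefficient $\lambda_2^{s-l-1}\lambda_1^{1/2-s}\log^2(2\lambda_1)$. Its sum over $\lambda_1$ is bounded because $s\le l+1$ and $l>-\frac12$. Square summability in $\lambda_2$ comes from $N$.

*The wave equation.* Let $\mu$ be the output frequency.

- If both inputs have frequency $\sim\lambda\gtrsim\mu$, Theorem 2 gives the coefficient $\mu\lambda^{-1/2-2s}\log^6A$. The factor $\mu$ absorbs all logarithms at low frequency. Summing in $\mu$ with the weights of $Y$ leaves $\lambda^{l+1/2-2s}\log^6(2\lambda)$, which is summable.
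- If the inputs have frequencies $\lambda'\ll\lambda\sim\mu$, Lemma 8.1 gives the coefficient $\lambda^{l-s}(\lambda')^{1/2-s}\log^2(2\lambda')$. Its sum over $\lambda'$ is bounded because $l\le s$ and $2s>l+\frac12$.

This proves (8.1).

**Part (a).** By (8.1), the Duhamel map is a contraction on a small ball of $X\times Y$ over $[0,T]$, with constants independent of $T$. This gives a global solution, uniqueness in the ball, and Lipschitz dependence.

Each dyadic piece of the profile has bounded quadratic variation on $[0,\infty)$, so it converges as $t\to\infty$. The supremum norms of the pieces are summable with the weights of $X$ and $Y$. Hence the profile converges in $H^s\times\mathcal H^l$. Negative times follow by time reversal.

**Part (b).** Let $N^0=e^{it|\nabla|}N_0$. We claim that $[0,\infty)$ splits into finitely many intervals such that $u\mapsto\mathcal I[(\operatorname{Re}N^0)u]$ has norm at most $\frac12$ on $X$, over every bounded subinterval of each.

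By (8.1) and density, it suffices to make this norm arbitrarily small when $N_0$ has finitely many dyadic pieces. By Theorem 2, Schrödinger frequencies above $\lambda_*$ then contribute $O(\lambda_*^{-1/3})$. So only finitely many frequency triples remain.

Suppose that, for one triple, the form $\Lambda(N^0,\cdot,\cdot)$ had norm at least $\epsilon>0$ on $V^2\times V^2$ over infinitely many disjoint intervals. By (T1) and Proposition 6.2, each of them would contain a subinterval on which two free waves of norm at most $1$ give $|\Lambda|\ge\epsilon'$, for a fixed $\epsilon'>0$. Glue $n$ such pairs together with suitable phases. Proposition 6.2 with $n_0=1$ then gives $n\epsilon'\le Cn^{1-\delta}$ for all $n$, which is impossible.

So the norm is small beyond some time $T$. On $[0,T]$, Bernstein's inequality makes it small on short intervals. This proves the claim.

On each of the finitely many intervals, (8.1) now gives a contraction for the pair $(u,N-N^0)$, provided its data are small. The norm of this pair grows by at most a fixed factor from one interval to the next. Its initial value is $(u_0,0)$, so the argument closes when $\|u_0\|_{H^s}\le\varepsilon(N_0)$. Scattering follows as in part (a). ∎

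## References

- [BBC] I. Bejenaru, V. Borges, T. Chan, *Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D*, arXiv:2610.22237.
- [BC] J. Bourgain, J. Colliander, *On wellposedness of the Zakharov system*, Int. Math. Res. Not. (1996).
- [BGHN] I. Bejenaru, Z. Guo, S. Herr, K. Nakanishi, *Well-posedness and scattering for the Zakharov system in four dimensions*, Anal. PDE 8 (2015).
- [BH] I. Bejenaru, S. Herr, *Convolutions of singular measures and applications to the Zakharov system*, J. Funct. Anal. 261 (2011).
- [C1] T. Candy, *Multi-scale bilinear restriction estimates for general phases*, Math. Ann. 375 (2019); arXiv:1707.08944.
- [C2] T. Candy, *Minimal non-scattering solutions for the Zakharov system*, arXiv:2205.08867.
- [CN] T. Candy, K. Nakanishi, *Scattering for the 4D Zakharov system below the ground state*, arXiv:2606.19634.
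- [F] D. Foschi, *Maximizers for the Strichartz inequality*, J. Eur. Math. Soc. 9 (2007).
- [G] Z. Guo, *Sharp spherically averaged Strichartz estimates for the Schrödinger equation*, arXiv:1406.2525.
- [GLNW] Z. Guo, S. Lee, K. Nakanishi, C. Wang, *Generalized Strichartz estimates and scattering for 3D Zakharov system*, Comm. Math. Phys. 331 (2014).
- [GN1] Z. Guo, K. Nakanishi, *Small energy scattering for the Zakharov system with radial symmetry*, Int. Math. Res. Not. (2014).
- [GN2] Z. Guo, K. Nakanishi, *Global dynamics above the ground state energy for the 3D Zakharov system*, arXiv:2608.14993.
- [GNW] Z. Guo, K. Nakanishi, S. Wang, *Global dynamics below the ground state energy for the Zakharov system in the 3D radial case*, Adv. Math. 238 (2013).
- [HHK] M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré C 26 (2009); erratum, 27 (2010).
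- [HPS] Z. Hani, F. Pusateri, J. Shatah, *Scattering for the Zakharov system in 3 dimensions*, Comm. Math. Phys. 322 (2013).
- [KeT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
- [KoT] H. Koch, D. Tataru, *Dispersive estimates for principally normal pseudodifferential operators*, Comm. Pure Appl. Math. 58 (2005).
- [Li] W. Littman, *$L^p$–$L^q$ estimates for singular integral operators arising from hyperbolic equations*, Proc. Sympos. Pure Math. 23 (1973).
- [MN] N. Masmoudi, K. Nakanishi, *Uniqueness of solutions for Zakharov systems*, Funkcial. Ekvac. 52 (2009).
- [OS] D. Oberlin, E. M. Stein, *Mapping properties of the Radon transform*, Indiana Univ. Math. J. 31 (1982).
- [PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [T] T. Tao, *Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates*, Math. Z. 238 (2001).
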